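\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ainf}{\mathbf{A}_{\inf}}
\newcommand{\Acris}{\mathbf{A}_{\mathrm{cris}}}
\newcommand{\At}{\tilde{\mathbf{A}}}
\newcommand{\Et}{\tilde{\mathbf{E}}}
\newcommand{\Dt}{\tilde{\mathbf{D}}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\im}{\mathrm{Im}\,}
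\newcommand{\isom}{\xrightarrow{\ \sim\ }}
\newcommand{\eps}{\epsilon}

\title{\textsc{$p$-adic representations and abelian schemes\\ in the perfectoid case}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textsc{Abstract.}
For a $p$-torsion free perfectoid ring $S$, we show that every $\ZZ_p$-local system on $S[1/p]$ comes from geometry: it is a direct summand of the Tate module of a principally polarised abelian scheme over $S$.
The main step is to prove that every \'etale $\varphi$-module over the perfect period ring of $S$ is a direct summand of one of height one.
Among the completions of algebraic extensions of $\QQ_p$, the perfectoid fields turn out to be exactly those for which all $p$-adic representations come from geometry.

\section{Introduction}

Fontaine's crystalline, semistable and de Rham representations are local models for the \'etale cohomology of algebraic varieties.
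A large part of integral $p$-adic Hodge theory consists in recognising them among all $p$-adic representations, by asking that the associated \'etale $\varphi$-module contain a lattice of \emph{finite height}.
For an unramified extension of $\QQ_p$ this is the theory of Wach modules \cite{Fon90, Wac96, Col99, Ber04}, which Abhinandan has extended to imperfect residue fields and to relative bases \cite{Abh23a, Abh23b}.
These theories give necessary conditions for a representation to occur in cohomology.
Behind them lies the question that motivated the definitions: \emph{which $p$-adic representations actually come from geometry?}

The theory of $(\varphi,\Gamma)$-modules involves two bases, the original one and a perfectoid cover of it, and the question makes sense for both.
We do not settle it over a discretely valued field.
Over a perfectoid base we answer it completely, in any dimension, integrally and for every prime $p$.

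\begin{thm}[Theorem \ref{thm:abelian}]\label{intro:main}
Let $S$ be a $p$-torsion free perfectoid ring.
Every $\ZZ_p$-local system on $\Spec S[1/p]$ is a direct summand of the $p$-adic Tate module of a principally polarised abelian scheme over $S$.
\end{thm}

For instance, an arbitrary $\ZZ_p$-local system on a smooth affinoid with a toric chart becomes a summand of a Tate module over the toric perfectoid cover.
That cover has a solvable Galois group and does not depend on the local system.
No further covering or localisation is needed.

\subsection{The classical case}

Let $K$ be a finite extension of $\QQ_p$.
A $\ZZ_p$-representation of $G_K$ is the Tate module of a $p$-divisible group over $O_K$ if and only if it is a lattice in a crystalline representation with Hodge--Tate weights in $\{0,1\}$ (see \cite{Kis06}).
So nothing is gained by passing to direct summands.
These representations are very special: by \cite{Ser79}, the simple factors of their algebraic monodromy groups are all of classical type.

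Next, let $L$ be the fraction field of the $p$-adic completion of $\ZZ_p[X_1,\ldots,X_d]_{(p)}$, or more generally one of the fields of \cite{Abh23a}.
The main result of op.\ cit.\ is that the $(\varphi,\Gamma)$-module of a representation of $G_L$ contains a Wach module, which is a lattice of finite $[p]_q$-height, exactly when the representation is crystalline.
The perfectoid field underlying this theory is the completion $\widehat{L}_\infty$ of $L(\mu_{p^\infty}, X_1^{1/p^\infty},\ldots,X_d^{1/p^\infty})$.

\subsection{The perfectoid case}

Let $S$ be a $p$-torsion free perfectoid ring.
We write $S=\Ainf/\xi$ with $\Ainf=W(S^\flat)$, and we let $\At$ be the $p$-adic completion of $\Ainf[1/\xi]$.
When $S$ is the ring of integers of $\widehat{L}_\infty$, the element $\xi$ is a unit multiple of $[p]_q$.
The functor $T\mapsto\Dt(T)$ identifies $\ZZ_p$-local systems on $\Spec S[1/p]$ with \'etale $\varphi$-modules over $\At$ (see \S\ref{sec:rings}).

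\begin{defi}
A \emph{module of height one} is a finite projective $\Ainf$-module $N$ with a Frobenius-semilinear endomorphism such that the cokernel of $\varphi^*N\to N$ is killed by $\xi$.
\end{defi}

\subsubsection{Main results}

Theorem \ref{intro:main} is deduced from the following statement.

\begin{thm}[Theorem \ref{thm:height}]\label{intro:height}
Every free \'etale $\varphi$-module of rank $n$ over $\At$ is a direct summand of $\At\otimes_{\Ainf}N$, for a free module $N$ of height one and rank $2n$.
\end{thm}

If $\Dt(T)$ is free of rank $n$, which is automatic over a perfectoid field, then the abelian scheme in Theorem \ref{intro:main} has relative dimension $8n$.
It is a deformation of one polarised supersingular abelian variety over $\FF_p$, which depends only on $p$ and $n$.
Thus a single residue disc of a Siegel modular variety is universal for all these local systems.

\begin{rem}
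One cannot avoid passing to a summand.
A $p$-divisible group of height one over a valuation ring is \'etale or multiplicative, so most characters are not Tate modules.
\end{rem}

Nor can one drop the perfectoid hypothesis.

\begin{thm}[Corollary \ref{cor:converse}]\label{intro:converse}
Let $K$ be the completion of an algebraic extension of $\QQ_p$.
Then $K$ is perfectoid if and only if every $p$-adic representation of $G_K$ is a subquotient of a Tate twist of the cohomology of a smooth proper variety over $K$.
\end{thm}

We give three further applications in \S\ref{sec:applications}.
Every connected linear algebraic group over $\QQ_p$, including $E_8$, is a quotient of the $p$-adic monodromy group of an abelian variety over the completion of $\QQ_p(\mu_{p^\infty})$ (Corollary \ref{cor:monodromy}).
Every $\ZZ_p$-representation of $G_{\QQ_p}$ or of $G_L$, de Rham or not, is a summand of a Tate module over a complete extension which leaves its image unchanged (Corollary \ref{cor:inflation}).
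Finally, at finite levels of the toric tower, any local system can be approximated to any precision by summands of Tate modules of abelian schemes of fixed dimension (Corollary \ref{cor:finite}).

\subsubsection{Strategy for the proof of Theorem \ref{intro:main}}

We look for a module of height one whose Frobenius matrix has the shape $\left(\begin{smallmatrix}X&\xi U\\1&0\end{smallmatrix}\right)$.
Over $\At$ it splits into two summands with Frobenius matrices $P_1$ and $P_2$, provided that $P_1-P_2$ is invertible and that both matrices satisfy the Riccati equation
\[
P=X+\xi U\varphi(P)^{-1}.
\]
We read this equation backwards.
The $\varphi$-conjugacy class of $P_1$ is prescribed, $P_2$ is free, and the problem is to make the coefficients $X$ and $U$ integral.

Since Frobenius is bijective, we can arrange that modulo $p$ the matrix $P_1$ has almost the size of a scalar $\xi^a$, for $a$ of our choice.
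If $0<a<1/(p+1)$, there is then an explicit solution modulo $p$.
The obstructions to lifting it lie in groups which are in general infinite-dimensional.
The key point is that, if also $a>1/(2p)$, they can all be absorbed into small integral changes of $X$ and $U$ (Proposition \ref{prop:linear}).
As $X$ and $U-1$ remain small, the resulting $p$-divisible group is a deformation of a power of a supersingular one.
Serre--Tate theory then provides the abelian scheme.

\subsubsection{Relation to other works}

Over $\QQ_p$, the Tate modules of abelian varieties with tame potentially good reduction were determined by Volkov \cite{Vol05}.
Over an algebraically closed perfectoid field, Scholze and Weinstein \cite{SW13} classified $p$-divisible groups by a lattice with a Hodge--Tate filtration; there the Galois group is trivial.
Fargues \cite{Far19} described $p$-divisible rigid analytic groups over any complete field in terms of Galois lattices with additional data, but these groups need not have an integral model.
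The classification of $p$-divisible groups over perfectoid rings is due to Lau \cite{Lau18} and Scholze--Weinstein \cite{SW20}, and we use it in the form given by Ansch\"utz and Le Bras \cite{ALB23}.
That classification does not say which local systems occur.

The closest precursor that we know is the theorem of Coates and Greenberg \cite{CG96}: over a deeply ramified field, the Kummer map of a formal group is surjective.
Proposition \ref{prop:linear} is an analogue of it, and Theorem \ref{intro:main} may be viewed as a non-abelian and relative counterpart.
For another characterisation of perfectoid fields in this circle of ideas, see \cite{Pon25}.
The ``if'' direction of Theorem \ref{intro:converse} is a quick consequence of a result of Iovita and Zaharescu \cite{IZ99}.

Several devices in the proof are standard.
Shrinking poles by negative powers of Frobenius, and improving a Frobenius matrix one $p$-adic digit at a time, are used in proofs of overconvergence (see \cite{KL15}).
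Lemma \ref{lem:constant} is Dwork's trick, and \S\ref{subsec:polarisation} is a variant of Zarhin's trick.

\subsection{Setup and notations}

We fix a prime $p$, and $p=2$ is allowed.
Perfectoid rings are understood in the sense of \cite[Definition 3.5]{BMS18}.
Throughout, $S$ is a $p$-torsion free perfectoid ring with tilt $S^\flat$.
The main examples are the rings $R^+$, for $(R,R^+)$ a perfectoid Huber pair over $\QQ_p$.
All $\ZZ_p$-local systems and $\ZZ_p$-representations have finite free stalks.
For a field $K$ we write $G_K$ for its absolute Galois group, and $O_K$ for its ring of integers if it is valued.
The Frobenius $\varphi$ acts on matrices entry by entry.

\subsection{Outline of the paper}

In \S\ref{sec:rings} we fix the period rings and state the results on $\varphi$-modules and $p$-divisible groups that we use.
Theorem \ref{intro:height} is proved in \S\ref{sec:height} and Theorem \ref{intro:main} in \S\ref{sec:abelian}.
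The applications, including Theorem \ref{intro:converse}, are in \S\ref{sec:applications}.

\section{Period rings and $p$-adic local systems}\label{sec:rings}

\subsection{Period rings}

Set $\Ainf:=W(S^\flat)$.
Its Frobenius is bijective.
As in \cite{ALB23}, we view $S$ as a quotient of $\Ainf$ through $\theta\circ\varphi^{-1}$, where $\theta$ is Fontaine's map.
The kernel is generated by a nonzerodivisor of the form $[x]+pv$ with $v$ a unit, and $S^\flat$ is $x$-adically complete (see \cite[\S3.2]{BMS18}).
Multiplying by $-v^{-1}$, we obtain a generator
\begin{equation}\label{eq:xi}
\xi=u[\varpi]-p,\qquad u\in\Ainf^\times,
\end{equation}
where $\varpi\in S^\flat$ denotes the reduction of $\xi$ modulo $p$.
Both $p$ and $\xi$ are nonzerodivisors of $\Ainf$, and $\Ainf/\xi$ is $p$-torsion free.
Hence $\varpi$ is a nonzerodivisor of $S^\flat$.
Set
\[
\Et:=S^\flat[1/\varpi],\qquad \At:=W(\Et).
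\]
The ring $\At$ is the $p$-adic completion of $\Ainf[1/\xi]$.
As $\Et$ is perfect, $\varpi^c$ is defined for every $c\in\ZZ[1/p]$.

\subsection{Local systems and $\varphi$-modules}

An \emph{\'etale $\varphi$-module} is a finite projective $\At$-module $D$ with an isomorphism $\varphi^*D\isom D$.

\begin{thm}[{\cite[Theorem 8.5.3]{KL15}, see also \cite[\S3]{BS23}}]\label{thm:phimod}
There is a rank preserving equivalence of $\otimes$-categories $T\mapsto\Dt(T)$ from $\ZZ_p$-local systems on $\Spec S[1/p]$ to \'etale $\varphi$-modules over $\At$.
\end{thm}

For $P\in\GL_n(\At)$, let $D(P)$ be the module $\At^n$ with Frobenius $x\mapsto P\varphi(x)$.
A morphism $D(P)\to D(P')$ is a matrix $F$ with $P'\varphi(F)=FP$.
In particular, $D(P)\simeq D(g^{-1}P\varphi(g))$ for all $g\in\GL_n(\At)$.

\begin{lem}\label{lem:free}
Every \'etale $\varphi$-module $D$ is a direct summand of some $D(P)$.
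\end{lem}
\begin{proof}
Choose a module $D'$ with $D\oplus D'\simeq\At^m$.
Since $\varphi^*D\simeq D$, we also have $D\oplus\varphi^*D'\simeq\At^m$.
Therefore
\[
\varphi^*(D'\oplus\At^m)\simeq\varphi^*D'\oplus D\oplus D'\simeq\At^m\oplus D'.
\]
So $D'\oplus\At^m$ admits the structure of an \'etale $\varphi$-module, and its direct sum with $D$ is free.
\end{proof}

\subsection{$p$-divisible groups}

For a quasi-regular semiperfectoid ring $R$, let $(\Delta_R,I)$ be the initial prism over $R$.
We need three cases.
For $R=S$ it is $(\Ainf,(\xi))$, and for $R=\FF_p$ it is $(\ZZ_p,(p))$.
If $R$ is the quotient of a perfect $\FF_p$-algebra by a nonzerodivisor, it is $(\Acris(R),(p))$, and the ring $\Acris(R)$ is $p$-adically complete and $p$-torsion free.

\begin{thm}[{\cite[Theorem 4.74, \S4.3 and \S5.4]{ALB23}}]\label{thm:dieudonne}
For $R$ quasi-regular semiperfectoid, there is a fully faithful contravariant functor $G\mapsto M(G)$ from $p$-divisible groups over $R$ to finite projective $\Delta_R$-modules with a Frobenius-semilinear endomorphism.
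It commutes with base change in $R$ and has the following properties.
\begin{enumerate}
\item[\textup{(1)}] For $R=\FF_p$, it is the classical Dieudonn\'e functor.
\item[\textup{(2)}] For $R=S$, its essential image consists of the modules of height one.
\item[\textup{(3)}] For $R=S$, we have $\At\otimes_{\Ainf}M(G)\simeq\Dt((T_pG)^\vee)$, where $T_pG$ is the Tate module of $G$ over $S[1/p]$.
\end{enumerate}
\end{thm}

\section{\'Etale $\varphi$-modules are stably of height one}\label{sec:height}

This section is devoted to the following precise form of Theorem \ref{intro:height}.

\begin{thm}\label{thm:height}
There is a negative power $\eps$ of $p$, depending only on $p$, with the following property.
For every $P\in\GL_n(\At)$, there exist $P'\in\GL_n(\At)$ and
\begin{equation}\label{eq:small}
X\in[\varpi^\eps]\,\Mat_n(\Ainf),\qquad U\in 1+[\varpi^\eps]\,\Mat_n(\Ainf),
\end{equation}
such that $D(Q)\simeq D(P)\oplus D(P')$, where
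\begin{equation}\label{eq:Q}
Q:=\begin{pmatrix}X&\xi U\\1&0\end{pmatrix}=\begin{pmatrix}X&U\\1&0\end{pmatrix}\begin{pmatrix}1&0\\0&\xi\end{pmatrix}.
\end{equation}
\end{thm}

The element $[\varpi^\eps]$ lies in the Jacobson radical of $\Ainf$, so the first factor in \eqref{eq:Q} belongs to $\GL_{2n}(\Ainf)$.
Hence $N(Q):=\Ainf^{2n}$, with Frobenius $x\mapsto Q\varphi(x)$, is a module of height one, and $\At\otimes N(Q)=D(Q)$.

\subsection{A Riccati equation}

\begin{lem}\label{lem:riccati}
Let $X,U$ be as in \eqref{eq:small}.
Let $P_1,P_2\in\GL_n(\At)$ be such that $P_1-P_2$ is invertible and
\begin{equation}\label{eq:riccati}
P_i=X+\xi U\varphi(P_i)^{-1}\qquad\text{for } i=1,2.
\end{equation}
Then $D(Q)\simeq D(P_1)\oplus D(P_2)$.
\end{lem}
\begin{proof}
Set $F:=\left(\begin{smallmatrix}1&1\\P_1^{-1}&P_2^{-1}\end{smallmatrix}\right)$.
By \eqref{eq:riccati} we have
\[
Q\varphi(F)=\begin{pmatrix}P_1&P_2\\1&1\end{pmatrix}=F\begin{pmatrix}P_1&0\\0&P_2\end{pmatrix}.
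\]
The matrix $F$ is invertible because $P_2^{-1}-P_1^{-1}=P_2^{-1}(P_1-P_2)P_1^{-1}$ is.
\end{proof}

We now fix the constants.
Since $2p>p+1$ and $(p-1)\ZZ[1/p]$ is dense in $\mathbb{R}$, we can choose
\[
a\in(p-1)\ZZ[1/p]\qquad\text{with}\qquad\frac1{2p}<a<\frac1{p+1}.
\]
Then $r:=2pa-1$ and $s:=1-(p+1)a$ are positive.
Choose a negative power $\eps$ of $p$ with
\begin{equation}\label{eq:eps}
3p\,\eps<\min(a,r,s).
\end{equation}
For $c\in\ZZ[1/p]$, set $\calM_c:=\varpi^c\,\Mat_n(S^\flat)$.
These subgroups exhaust $\Mat_n(\Et)$, and they satisfy $\calM_c\calM_{c'}\subset\calM_{c+c'}$ and $\varphi(\calM_c)=\calM_{pc}$.
By the completeness of $S^\flat$, the set $1+\calM_\eps$ is a group under multiplication.
Below, a bar denotes reduction modulo $p$, or a matrix over $\Et$ which will later be lifted to $\At$.

\subsection{A solution modulo $p$}

\begin{lem}\label{lem:normalise}
For every $P\in\GL_n(\At)$ there is $P_1\in\GL_n(\At)$ with $D(P_1)\simeq D(P)$ and
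\begin{equation}\label{eq:P1}
\bar P_1\in\calM_{a-\eps},\qquad \bar P_1^{-1}\in\calM_{-a-\eps}.
\end{equation}
\end{lem}
\begin{proof}
For $g=\varphi^{-1}(P)^{-1}$ we have $g^{-1}P\varphi(g)=\varphi^{-1}(P)$.
So we may replace $P$ by $\varphi^{-k}(P)$ for any $k\geqslant0$.
For $k$ large, this puts both $\bar P$ and $\bar P^{-1}$ in $\calM_{-\eps}$.
Now take for $g$ the scalar matrix $[\varpi^{a/(p-1)}]$, which gives $P_1=[\varpi^a]P$.
\end{proof}

Fix $P_1$ as in Lemma \ref{lem:normalise} and define the following elements of $\GL_n(\Et)$:
\[
\bar P_2:=\varphi^{-1}\big(-\varpi\bar P_1^{-1}\big),\qquad \bar B_i:=\varpi\,\varphi(\bar P_i)^{-1}\quad\text{for } i=1,2.
\]
By construction $\bar B_2=-\bar P_1$.
Note that $1-pa=a+s$ and $1-a=pa+s$.
So \eqref{eq:P1} and \eqref{eq:eps} give
\begin{equation}\label{eq:sizes}
\bar P_2\in\calM_{a+(s-\eps)/p}\subset\calM_{a+2\eps},\qquad
\bar B_1\in\calM_{a+s-p\eps}\subset\calM_{a+2\eps},\qquad
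\bar B_1^{-1}\in\calM_{-a-s-p\eps}.
\end{equation}
In particular $\bar P_2\bar P_1^{-1}$ and $\bar B_1\bar P_1^{-1}$ lie in $\calM_\eps$, and therefore
\begin{equation}\label{eq:differences}
\bar P_1-\bar P_2\in(1+\calM_\eps)\bar P_1,\qquad \bar B_1-\bar B_2\in(1+\calM_\eps)\bar P_1.
\end{equation}

\begin{lem}\label{lem:modp}
There exist $\bar X\in\calM_\eps$ and $\bar U\in1+\calM_\eps$ with $\bar P_i=\bar X+\bar U\bar B_i$ for $i=1,2$.
\end{lem}
\begin{proof}
Both equations are satisfied by $\bar U:=(\bar P_1-\bar P_2)(\bar B_1-\bar B_2)^{-1}$ and $\bar X:=\bar P_1-\bar U\bar B_1$.
We have $\bar U\in1+\calM_\eps$ by \eqref{eq:differences}.
Then $\bar X\in\calM_{a-\eps}\subset\calM_\eps$ by \eqref{eq:P1} and \eqref{eq:sizes}.
\end{proof}

\subsection{The linearised equation}

The derivative of $P_i-X-\xi U\varphi(P_i)^{-1}$ with respect to $P_i$, at the solution just found, is the additive endomorphism
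\[
\ell_i(Z):=Z+\bar U\bar B_i\,\varphi(Z)\,\varphi(\bar P_i)^{-1}
\]
of $\Mat_n(\Et)$.
We may move $P_2$ freely, but we may move $P_1$ only within its $\varphi$-conjugacy class.
So we set $L_1(W):=\ell_1(\bar P_1\varphi(W)-W\bar P_1)$ and $L_2:=\ell_2$.
Using $\bar B_i\varphi(\bar P_i)=\varpi$ and $\bar B_2=-\bar P_1$, we find
\begin{align}
L_1(W)&=\bar U\varphi^2(W)\bar B_1+(\bar P_1-\bar U\bar B_1)\varphi(W)-W\bar P_1,\label{eq:L1}\\
L_2(Z)&=\varpi^{-1}\bar U\bar P_1\varphi(Z)\bar P_1+Z.\label{eq:L2}
\end{align}

\begin{lem}\label{lem:cokernel}
We have $\Mat_n(\Et)=\im L_1+\calM_\eps$ and $\Mat_n(\Et)=\im L_2+\calM_{a+2\eps}$.
\end{lem}
\begin{proof}
In each case we invert the first term of the operator and estimate the others.

Let $H\in\calM_c$ with $c<\eps$, and set $W:=\varphi^{-2}(\bar U^{-1}H\bar B_1^{-1})$.
By \eqref{eq:sizes} we have $W\in\calM_w$, where $w:=(c-a-s-p\eps)/p^2<0$.
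The first term of \eqref{eq:L1} equals $H$.
Since $pw<w$, the other two terms lie in $\calM_{a-\eps+pw}$.
Using $pa-a-s=r$ and \eqref{eq:eps}, we compute
\[
a-\eps+pw=\frac{c+r}{p}-2\eps\geqslant\frac cp+\eps.
\]
Hence $\calM_c\subset\im L_1+\calM_{c/p+\eps}$ whenever $c<\eps$.
The iterates of the map $c\mapsto c/p+\eps$ converge to $p\eps/(p-1)$, which is larger than $\eps$.
So finitely many steps give the first claim.

Next, let $H\in\calM_{a+c}$, and set $Z:=\varphi^{-1}(\varpi\bar P_1^{-1}\bar U^{-1}H\bar P_1^{-1})$.
By \eqref{eq:L2} we have $L_2(Z)-H=Z$.
By \eqref{eq:P1} we have $Z\in\calM_z$, where
\[
z:=\frac{1-a+c-2\eps}{p}=a+\frac{c+s-2\eps}{p}\geqslant a+\frac cp+2\eps.
\]
The inequality holds because $s>3p\eps\geqslant(2p+2)\eps$.
The iterates of $c\mapsto c/p+2\eps$ converge to a limit larger than $2\eps$, which gives the second claim.
\end{proof}

\begin{prop}\label{prop:linear}
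For all $H_1,H_2\in\Mat_n(\Et)$, there exist $W,Z\in\Mat_n(\Et)$ and $x,y\in\calM_\eps$ such that
\[
H_1+L_1(W)=x+y\bar B_1,\qquad H_2+L_2(Z)=x+y\bar B_2.
\]
\end{prop}
\begin{proof}
By Lemma \ref{lem:cokernel}, we can first choose $W$ so that $h_1:=H_1+L_1(W)$ lies in $\calM_\eps$.
We can then choose $Z$ so that $h_2:=H_2+L_2(Z)$ lies in $h_1+\calM_{a+2\eps}$.
Both equations are satisfied by
\[
y:=(h_1-h_2)(\bar B_1-\bar B_2)^{-1},\qquad x:=h_1-y\bar B_1.
\]
By \eqref{eq:P1} and \eqref{eq:differences}, the matrix $(\bar B_1-\bar B_2)^{-1}$ lies in $\calM_{-a-\eps}$.
Hence $y\in\calM_\eps$, and then $x\in\calM_\eps$.
\end{proof}

\subsection{Obtaining the module of height one}

\begin{proof}[Proof of Theorem \ref{thm:height}]
Take $P_1$ as in Lemma \ref{lem:normalise}.
Lift $\bar P_2$ to $P_2\in\GL_n(\At)$, and lift the matrices $\bar X$ and $\bar U$ of Lemma \ref{lem:modp} to matrices $X$ and $U$ satisfying \eqref{eq:small}.
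Then \eqref{eq:riccati} holds modulo $p$.

Suppose that $(P_1,P_2,X,U)$ has these reductions modulo $p$, satisfies \eqref{eq:small}, and satisfies \eqref{eq:riccati} modulo $p^k$ for some $k\geqslant1$.
Let $H_i$ be the reduction modulo $p$ of $p^{-k}(P_i-X-\xi U\varphi(P_i)^{-1})$.
Take $W,Z,x,y$ from Proposition \ref{prop:linear}.
Lift them to $\tilde W,\tilde Z\in\Mat_n(\At)$ and $\tilde x,\tilde y\in[\varpi^\eps]\Mat_n(\Ainf)$.
Set $g_k:=1+p^k\tilde W$ and replace the quadruple by
\[
\big(g_k^{-1}P_1\varphi(g_k),\ \ P_2+p^k\tilde Z,\ \ X+p^k\tilde x,\ \ U+p^k\tilde y\big).
\]
Modulo $p^{k+1}$, the two errors in \eqref{eq:riccati} become
\[
p^k\big(H_1+L_1(W)-x-y\bar B_1\big)\qquad\text{and}\qquad p^k\big(H_2+L_2(Z)-x-y\bar B_2\big),
\]
and both vanish.

The rings $\At$ and $\Ainf$ are $p$-adically complete.
So the quadruples converge to a solution of \eqref{eq:riccati} which satisfies \eqref{eq:small}.
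The products $g_1g_2\cdots g_k$ converge in $\GL_n(\At)$, so the limit still satisfies $D(P_1)\simeq D(P)$.
Finally, $P_1-P_2$ is invertible, since it is invertible modulo $p$ by \eqref{eq:differences}.
Lemma \ref{lem:riccati} now gives the theorem, with $P'=P_2$.
\end{proof}

\section{Local systems come from abelian schemes}\label{sec:abelian}

Fix an elliptic curve $E$ over $\FF_p$ whose Frobenius endomorphism has square $-p$.
Such a curve exists for every $p$ (see \cite[Theorem 4.1]{Wat69}).
With $\eps$ as in Theorem \ref{thm:height}, set $\eta:=\eps/p^2$ and let $\pi\in S$ be the image of $[\varpi^\eta]$.
By \eqref{eq:xi}, $p$ is a unit multiple of $\pi^{1/\eta}$.
So $S$ is $\pi$-adically complete, and
\[
S_0:=S/\pi=\Ainf/(p,[\varpi^\eta])=S^\flat/\varpi^\eta.
\]
In view of Lemma \ref{lem:free}, the following result implies Theorem \ref{intro:main}.

\begin{thm}\label{thm:abelian}
Let $T$ be a $\ZZ_p$-local system on $\Spec S[1/p]$, and suppose that $\Dt(T)$ is a direct summand of a free \'etale $\varphi$-module of rank $n$.
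Then there is a principally polarised abelian scheme $A$ over $S$, of relative dimension $8n$, such that $A_{S_0}\simeq E^{8n}_{S_0}$ and $T$ is a direct summand of $T_pA$.
\end{thm}

The dual $\Dt(T^\vee)$ is also a direct summand of $D(P)$, for some $P\in\GL_n(\At)$.
Let $Q$ be the matrix attached to $P$ by Theorem \ref{thm:height}.
By Theorem \ref{thm:dieudonne}\,(2), there is a $p$-divisible group $G$ over $S$ with $M(G)=N(Q)$.
By Theorem \ref{thm:dieudonne}\,(3) and Theorem \ref{thm:phimod}, the local system $T$ is a direct summand of $T_pG$.
It remains to realise $G$ as a direct factor of the $p$-divisible group of an abelian scheme.

\subsection{Reduction of the $p$-divisible group}

\begin{lem}\label{lem:constant}
We have $G_{S_0}\simeq E^n[p^\infty]_{S_0}$.
\end{lem}
\begin{proof}
The Dieudonn\'e module of $E[p^\infty]$ is torsion free of rank one over the discrete valuation ring $\ZZ_p[\varphi]/(\varphi^2+p)$, so it is free over this ring.
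Hence the Dieudonn\'e module of $E^n[p^\infty]$ has a basis in which Frobenius is given by the block matrix
\[
Q_0:=\begin{pmatrix}0&-p\\1&0\end{pmatrix}.
\]
By \eqref{eq:xi} and \eqref{eq:small}, we have $Q\equiv Q_0$ modulo $[\varpi^\eps]$.

Let $\Delta:=\Acris(S_0)$, and consider the map of prisms $(\Ainf,(\xi))\to(\Delta,(p))$ induced by $S\to S_0$.
The image $z$ of $[\varpi^\eta]$ satisfies $\varphi(z)=z^p$.
It lies in $p\Delta$, because $S\to\Delta/p$ factors through $S_0$.
We continue to write $Q$ for the image of $Q$ in $\Mat_{2n}(\Delta)$, so that $Q-Q_0$ is divisible by $z^{p^2}$.
Define matrices over $\Delta[1/p]$ by
\[
Y_0:=1,\qquad Y_{k+1}:=Q\varphi(Y_k)Q_0^{-1}.
\]
Then $Y_1-Y_0=(Q-Q_0)Q_0^{-1}$, and $Y_{k+1}-Y_k=Q\varphi(Y_k-Y_{k-1})Q_0^{-1}$ for $k\geqslant1$.
As $pQ_0^{-1}$ is integral, induction gives
\[
Y_{k+1}-Y_k\in p^{-k-1}z^{p^{k+2}}\Mat_{2n}(\Delta)\subset p^{\,p^{k+2}-k-1}\Mat_{2n}(\Delta).
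\]
So the $Y_k$ converge to a matrix $Y\in1+p\Mat_{2n}(\Delta)$ with $Q\varphi(Y)=YQ_0$.
This matrix is an isomorphism $M(E^n[p^\infty]_{S_0})\isom M(G_{S_0})$.
The claim follows from the full faithfulness in Theorem \ref{thm:dieudonne}.
\end{proof}

\subsection{A polarisation which lifts}\label{subsec:polarisation}

Let $\Lambda$ be the $E_8$ lattice.
It is positive definite, even and unimodular of rank $8$.
The tensor product of its bilinear form with the product polarisation of $E^n$ is therefore a principal polarisation $\lambda_0$ of
\[
A_0:=\Lambda\otimes_\ZZ E^n\simeq E^{8n}.
\]
For a $p$-divisible group $H$ with Cartier dual $H^\vee$, we equip $H\times H^\vee$ with its standard principal quasi-polarisation $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

\begin{lem}\label{lem:hyperbolic}
For $H_0:=E^{4n}[p^\infty]$, we have $(A_0[p^\infty],\lambda_0)\simeq H_0\times H_0^\vee$ as quasi-polarised $p$-divisible groups.
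\end{lem}
\begin{proof}
For every $p$, an even unimodular $\ZZ_p$-lattice is determined by its rank and its determinant modulo squares of units (see \cite[Chapter 15]{CS99}).
Hence $\Lambda\otimes\ZZ_p$ is an orthogonal sum of four hyperbolic planes.
Let $\mu:H_0\isom H_0^\vee$ be the antisymmetric isomorphism induced by the product polarisation of $E^{4n}$.
A hyperbolic basis of $\Lambda\otimes\ZZ_p$ identifies $A_0[p^\infty]$ with $H_0\times H_0$, and $\lambda_0$ with $\left(\begin{smallmatrix}0&\mu\\\mu&0\end{smallmatrix}\right)$.
It remains to identify the second factor with $H_0^\vee$ through $\mu$.
\end{proof}

\subsection{Obtaining the abelian scheme}\label{subsec:moduli}

Fix an integer $\nu\geqslant3$ prime to $p$, and let $\mathcal{N}$ be the finite \'etale group scheme over $\ZZ_p$ lifting $A_0[\nu]$.
Consider principally polarised abelian schemes of relative dimension $8n$, together with an isomorphism of their $\nu$-torsion with $\mathcal{N}$.
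This moduli problem is an unramified twist of the usual one, so it is represented by a smooth quasi-projective $\ZZ_p$-scheme $\mathcal{A}$ (see \cite[Theorem 7.9]{MFK94} and \cite[Chapter I]{FC90}).
Let $\mathcal{U}\subset\mathcal{A}$ be an affine open neighbourhood of the $\FF_p$-point given by $(A_0,\lambda_0)$.

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
Set $\mathcal{G}:=G^4\times(G^4)^\vee$, with its standard quasi-polarisation.
By Lemmas \ref{lem:constant} and \ref{lem:hyperbolic}, it lifts $(A_0[p^\infty],\lambda_0)_{S_0}$.

The Serre--Tate theorem \cite[Theorem 1.2.1]{Kat81} says that, along a nilpotent thickening of rings in which $p$ is nilpotent, lifting an abelian scheme or a homomorphism is equivalent to lifting it on $p$-divisible groups.
Apply it to $S/\pi^m\to S_0$ for all $m\geqslant1$.
We obtain a compatible system of abelian schemes $A_m$ over $S/\pi^m$ with $A_m[p^\infty]\simeq\mathcal{G}_{S/\pi^m}$, together with isomorphisms $\lambda_m:A_m\isom A_m^\vee$ lifting $\lambda_0$.
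Each $\lambda_m$ is symmetric by the uniqueness of lifts, and it is a polarisation because this is a condition on fibres.
The tautological level structure on $A_0$ lifts uniquely to $A_m$.

We thus have compatible morphisms $\Spec S/\pi^m\to\mathcal{A}$.
Their set-theoretic image is the single point given by $(A_0,\lambda_0)$, so they factor through $\mathcal{U}$.
As $\mathcal{U}$ is affine and $S$ is $\pi$-adically complete, they define a point of $\mathcal{U}(S)$.
Let $A$ be the corresponding principally polarised abelian scheme.
The compatible isomorphisms $A[p^k]\simeq\mathcal{G}[p^k]$ over the rings $S/\pi^m$ come from isomorphisms over $S$, since both group schemes are finite locally free.
Hence $A[p^\infty]\simeq\mathcal{G}$.
So $T_pG$, and with it $T$, is a direct summand of $T_pA$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Perfectoid fields}

\begin{cor}\label{cor:field}
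Let $K$ be a perfectoid field containing $\QQ_p$.
Every $\ZZ_p$-representation of $G_K$ of rank $n$ is a direct summand of $T_pA$, for a principally polarised abelian variety $A$ over $K$ of dimension $8n$ with good supersingular reduction.
\end{cor}
\begin{proof}
For $S=O_K$, the ring $\At=W(K^\flat)$ is a discrete valuation ring.
So $\Dt(T)$ is free of rank $n$, and Theorem \ref{thm:abelian} applies.
\end{proof}

\begin{cor}\label{cor:converse}
Let $K$ be the completion of an algebraic extension of $\QQ_p$.
The following are equivalent.
\begin{enumerate}
\item[\textup{(1)}] The field $K$ is perfectoid.
\item[\textup{(2)}] Every $\ZZ_p$-representation of $G_K$ is a direct summand of the Tate module of an abelian variety over $K$.
\item[\textup{(3)}] Every $p$-adic representation of $G_K$ is a subquotient of $H^i_{\textup{\'et}}(Y_{\overline K},\QQ_p(j))$, for some smooth proper variety $Y$ over $K$ and some integers $i,j$.
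\end{enumerate}
\end{cor}
\begin{proof}
Corollary \ref{cor:field} shows that (1) implies (2).
Since $T_pA[1/p]\simeq H^1_{\textup{\'et}}(A^\vee_{\overline K},\QQ_p(1))$, (2) implies (3).

Suppose that $K$ is not perfectoid.
Then $K$ is the completion of an extension of $\QQ_p$ which is not deeply ramified (see \cite{CG96} and \cite[\S6.6]{GR03}).
By \cite[\S3]{IZ99}, it follows that $\CC_p(m)^{G_K}=0$ for all integers $m\neq0$.
Let $\chi$ be the cyclotomic character, and let $\ell$ be a prime not dividing $2p(p-1)$.
The character $\chi^{2(p-1)}$ takes values in the pro-$p$ group $1+2p\ZZ_p$, so it has a continuous $\ell$-th root $\psi$.

Assume that $\psi$ is a subquotient as in (3).
The Hodge--Tate spectral sequence \cite[Theorem 3.20]{Sch13},
\[
H^{i_1}(Y,\Omega^{i_2}_{Y/K})\otimes_K\CC_p(-i_2)\ \Longrightarrow\ H^{i_1+i_2}_{\textup{\'et}}(Y_{\overline K},\QQ_p)\otimes_{\QQ_p}\CC_p,
\]
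is $G_K$-equivariant by functoriality.
Comparing Jordan--H\"older factors of semilinear representations, we get $\CC_p(\psi)\simeq\CC_p(m)$ for some integer $m$.
Taking $\ell$-th tensor powers gives $\CC_p(2(p-1)-\ell m)\simeq\CC_p$.
As $2(p-1)-\ell m\neq0$, this is a contradiction.
So (3) implies (1).
\end{proof}

\begin{cor}\label{cor:monodromy}
Let $K$ be the completion of $\QQ_p(\mu_{p^\infty})$, and let $\mathbf{H}$ be a connected linear algebraic group over $\QQ_p$.
Then there is an abelian variety $A$ over $K$ such that $\mathbf{H}$ is a quotient of the Zariski closure of the image of $G_K$ in $\GL(T_pA[1/p])$.
\end{cor}
\begin{proof}
By tilting, $G_K$ is the absolute Galois group of $\FF_p(\!(t)\!)$.
So its maximal pro-$p$ quotient is free of infinite rank (see \cite[II.2.2]{Ser97}).
A compact open pro-$p$ subgroup of $\mathbf{H}(\QQ_p)$ is topologically finitely generated, so it is a quotient of $G_K$.
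It is also Zariski dense in $\mathbf{H}$.
Now apply Corollary \ref{cor:field} to a stable lattice in a faithful representation of $\mathbf{H}$.
\end{proof}

\subsection{Representations of arbitrary $p$-adic fields}

\begin{cor}\label{cor:inflation}
Let $K$ be a complete extension of $\QQ_p$ with a valuation of rank one.
There is a complete extension $K'/K$ such that $G_{K'}\to G_K$ is surjective, and such that every $\ZZ_p$-representation of $G_K$, viewed as a representation of $G_{K'}$, is a direct summand of the Tate module of an abelian variety over $K'$ with good reduction.
\end{cor}
\begin{proof}
By Corollary \ref{cor:field}, it suffices to find a perfectoid field $K'$ for which $G_{K'}\to G_K$ is surjective.

Let $b\in O_K$ and choose $\beta\in\overline K$ with $\beta^p=b$.
Any two $p$-th roots of $b$ are at distance at most $|p|^{1/(p-1)}$.
So the Gauss norm on $\overline K(x)$ attached to the disc $|x-\beta|\leqslant|p|^{1/p}$ is $G_K$-invariant.
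Its restriction to $K(x)$ therefore extends uniquely to $K_1(x)$, for each finite Galois extension $K_1/K$.
Let $K_b$ be the completion of $K(x)$ for this norm.
Then $K_b\otimes_KK_1$ is a field for all such $K_1$, that is, $G_{K_b}\to G_K$ is surjective.
Moreover, $|x|\leqslant1$ and $|x^p-b|=|p|$, so $b$ is a $p$-th power in $O_{K_b}/p$.

Surjectivity on Galois groups is preserved in towers and in increasing unions.
It is also preserved by completing such a union, since the union is henselian.
Well-order $O_K$ and perform the construction above successively for all its elements.
Repeat the whole process countably many times, and let $K'$ be the completion of the union.
Then Frobenius is surjective on $O_{K'}/p$.
The step $b=0$ provides an element of norm $|p|^{1/p}$, and its successive $p$-th roots modulo $p$ show that the valuation of $K'$ is not discrete.
Hence $K'$ is perfectoid.
\end{proof}

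\subsection{Finite levels of the tower}

\begin{cor}\label{cor:finite}
Let $R_0\subset R_1\subset\cdots$ be $p$-adically complete and $p$-torsion free rings, such that the $p$-adic completion $S$ of $R_\infty:=\bigcup_kR_k$ is perfectoid.
Let $T$ be a $\ZZ_p$-local system on $\Spec R_0[1/p]$.
Then there is an integer $g$ with the following property.
For every $m\geqslant1$, there exist $k$ and a principally polarised abelian scheme $A$ over $R_k$, of relative dimension $g$, such that $T/p^m$ is a direct summand of $A[p^m]$ over $R_k[1/p]$.
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:abelian} to the pullback of $T$ to $S[1/p]$.
Set $g=8n$, and let $\mathcal{U}$ be as in \S\ref{subsec:moduli}, with universal abelian scheme $A^{\mathrm{univ}}$.
Let $\mathcal{Y}$ be the scheme over $\mathcal{U}_{R_\infty[1/p]}$ classifying pairs of homomorphisms
\[
T/p^m\longrightarrow A^{\mathrm{univ}}[p^m]\longrightarrow T/p^m
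\]
whose composition is the identity.
It is finite \'etale over $\mathcal{U}_{R_\infty[1/p]}$, so it is smooth and affine over $R_\infty[1/p]$.
The points of $\mathcal{Y}(S[1/p])$ lying over $\mathcal{U}(S)$ form an open subset for the $p$-adic topology.
This subset is nonempty by the proof of Theorem \ref{thm:abelian}.

The pair $(R_\infty,pR_\infty)$ is henselian, so $\mathcal{Y}(R_\infty[1/p])$ has dense image in $\mathcal{Y}(S[1/p])$ by \cite[Proposition 5.4.21]{GR03}.
An element of $R_\infty[1/p]$ which maps into $S$ belongs to $R_\infty$.
So we obtain a point of $\mathcal{Y}(R_\infty[1/p])$ lying over $\mathcal{U}(R_\infty)$.
By finite presentation, both points are defined at some finite level $k$.
\end{proof}

\begin{rem}
Corollary \ref{cor:finite} applies to the towers $R_k=R[\mu_{p^k},X_1^{1/p^k},\ldots,X_d^{1/p^k}]$ used in the theory of Wach modules \cite{Abh23a, Abh23b}.
For $R=O_L$ one may take $g=8\,\mathrm{rk}\,T$.
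\end{rem}

\end{document}
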